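\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\newcommand\Tr{{\rm Tr\,}}
\newcommand\R{\mathbb R}
\newcommand\A{\mathcal A}
\newcommand\re{{\rm Re\,}}
\newtheorem{thm}{Theorem}
\newtheorem{rem}{Remark}
\begin{document}

\title{Lieb-Thirring constants from a Hardy inequality\\ for orthonormal systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a Hardy inequality for the kernel of a finite rank projection in an arbitrary magnetic field. For $d\ge3$ and $\gamma\ge1$ it yields Lieb-Thirring inequalities with $R_d$ times the semi-classical constant, where $R_3<1.1448$ and $R_d$ decreases to $9/8$. This improves on the factor $2/\sqrt3=1.1547\dots$ of Read and Schulz.
\end{abstract}

\noindent{\small {\sl Key-words:\/} Hardy inequalities; magnetic Schr\"odinger operator; Lieb-Thirring inequalities. {\sl MSC:\/} Primary: 35P15; Secondary: 81Q10}

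%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

Given $\A\in L^2_{\rm loc}(\R^d,\R^d)$ and $0\le V\in L^{\gamma+d/2}(\R^d)$, let $\{\lambda_n\}$ be the negative eigenvalues of
\begin{equation*}
H(\A)=(i\,\nabla+\A)^2-V
\end{equation*}
in $L^2(\R^d)$. We are interested in the factor $R$ in the inequality of Lieb and Thirring \cite{LT}
\begin{equation}\label{LTh}
\sum|\lambda_n|^\gamma\le R\,L^{cl}_{d,\gamma}\int_{\R^d}V^{\gamma+d/2}\,dx\,,\qquad
L^{cl}_{d,\gamma}=\frac{\Gamma(\gamma+1)}{(4\pi)^{d/2}\,\Gamma(\gamma+1+d/2)}\,.
\end{equation}

Laptev and Weidl \cite{LW} proved \eqref{LTh} with $R=1$ for all $d\ge1$, all $\A$ and $\gamma\ge3/2$. For $\gamma\ge1$, Dolbeault, Laptev and Loss \cite{DLL} obtained $R=\pi/\sqrt3=1.8138\dots$ from a matrix version of the argument of Eden and Foias \cite{EF}. The factor was lowered to $1.456$ in \cite{FHJN} and to $1.44655$ in \cite{CR}. Recently Read and Schulz \cite{RS} found the sharp one-dimensional inequality for $\gamma=1$ and operator-valued potentials. It gives $R=2/\sqrt3$ in every dimension, and this is optimal for $d=1$. We refer to \cite{O} for sharp one-dimensional matrix inequalities with $1/2<\gamma<3/2$, to \cite{FI} for $d=2$ and small $\gamma$, and to \cite{CDL} for another refinement of the lifting in dimension. These three papers are not used below.

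Our purpose is to go below $2/\sqrt3$ when $d\ge3$. Put
\begin{equation*}
C_d=\frac{8\,d^2\,(d+2)}{(d^2-1)(7d+12)}\,,\qquad F_d(R)=R+\frac{(R-1)^2}{2-R+\frac4d\,(R-1)}\,.
\end{equation*}
The numbers $C_d$ decrease to $8/7$, and $F_d$ is increasing on $[1,2)$. Hence the equation
\begin{equation}\label{Rd}
F_d(R)=\min\Big\{\frac4{3R}\,,\;C_d\Big\}
\end{equation}
has exactly one solution $R_d$ in $(1,2/\sqrt3)$.

\begin{thm}\label{main}
Let $d\ge3$ and $\gamma\ge1$. Then for every $\A\in L^2_{\rm loc}(\R^d,\R^d)$ the inequality \eqref{LTh} holds with $R=R_d$.
\end{thm}

\begin{rem}
As $d$ grows, $F_d(R)$ increases to $1/(2-R)$, so that $R_d$ decreases to $9/8$. Substitution in \eqref{Rd} gives
\begin{equation*}
R_3<1.1448\,,\quad R_4<1.1444\,,\quad R_{20}<1.1391\,,\quad R_{100}<1.1277\,.
\end{equation*}
In high dimensions the minimum in \eqref{Rd} equals $C_d$, and the result can then be obtained without \cite{RS}.
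\end{rem}

\begin{rem}
For $\A=0$, $\gamma=1$ and $d\ge3$, the conjecture of Lieb and Thirring is that $R=1$. Theorem \ref{main} falls short of this, and its gain in low dimensions is small.
\end{rem}

We deduce Theorem \ref{main} from a Hardy inequality for orthonormal systems. Its left hand side is the scalar product of the gradient of the system with a vector built from a Riesz type transform of the matrix density. In Section 2 we bound the length of this vector in two ways. In Section 3 we use a sum rule to bound from below its angle with the gradient.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Two inequalities for matrix densities}

From now on $d\ge3$. Let $D=\nabla-i\A$, and let $H^1_\A$ be the completion of $C_0^\infty(\R^d)$ in the norm $(\|Df\|^2+\|f\|^2)^{1/2}$. Take functions $\phi_1,\dots,\phi_N\in H^1_\A$ which are orthonormal in $L^2(\R^d)$, arrange them in a column $\phi$, and set
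\begin{equation*}
U(x,y)=\sum_{n=1}^N\phi_n(x)\,\overline{\phi_n(y)}\,,\qquad P(x)=\phi(x)\,\phi(x)^*\,.
\end{equation*}
The $N\times N$ matrices $P(x)$ satisfy
\begin{equation}\label{norm}
\int P(x)\,dx=I\,,\qquad \Tr\big[P(x)\,P(y)\big]=|U(x,y)|^2\,.
\end{equation}
We shall compare the quantities
\begin{equation*}
T=\sum_{n=1}^N\|D\phi_n\|^2\,,\qquad Z=\|U\|_*^2:=\frac{d\,(d-2)}2\iint\frac{|U(x,y)|^2}{|x-y|^2}\,dx\,dy\,.
\end{equation*}
Regard $L^2(\R^d,\mathbb C^N)^d$ as a real Hilbert space with the scalar product $\langle f,g\rangle=\re\sum_k\int f_k^*\,g_k\,dx$. Define two of its elements, $p$ and $b$, by
\begin{equation*}
p_k=D_k\phi\,,\qquad b_k=-\,d\,B_k\,\phi\,,\qquad B_k(x)=\int\frac{x_k-y_k}{|x-y|^2}\,P(y)\,dy\,.
\end{equation*}

The diamagnetic inequality and the usual Hardy inequality give
\begin{equation*}
\sup_x\int\frac{|f(y)|^2}{|x-y|^2}\,dy\le\frac4{(d-2)^2}\,\|Df\|^2\,.
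\end{equation*}
Thus the Hermitian matrices $B_k(x)$ are bounded, and $T$, $Z$, $p$, $b$ depend continuously on $\phi\in(H^1_\A)^N$. By approximation and orthonormalisation we may therefore assume in this section that $\phi_n\in C_0^\infty(\R^d)$.

For any Hermitian matrix $K$ one has
\begin{equation}\label{dP}
\re\big[(K\phi)^*\,D_k\phi\big]=\tfrac12\,\Tr\big[K\,\partial_kP\big]\,.
\end{equation}
Since ${\rm div}\,(x/|x|^2)=(d-2)/|x|^2$, an integration by parts shows that
\begin{equation}\label{pb}
\|p\|^2=T\,,\qquad\langle p,b\rangle=Z\,.
\end{equation}

We also need an averaging formula. For a $(d-2)$-dimensional subspace $L$ of $\R^d$ and $x'\in L^\perp$, let $\Sigma=x'+L$. We write $\int d\Sigma$ for integration over $x'$ followed by the rotation invariant average over $L$. In polar coordinates, the average of $\int_Lg$ equals $\int_{\R^d}g(r)\,|r|^{-2}\,dr$ multiplied by $|\mathbb S^{d-3}|/|\mathbb S^{d-1}|=(d-2)/(2\pi)$. Hence
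\begin{equation}\label{planes}
\int d\Sigma\int_\Sigma\int_\Sigma f(y,z)\,dy\,dz=\frac{d-2}{2\pi}\iint\frac{f(y,z)}{|y-z|^2}\,dy\,dz
\end{equation}
whenever the right hand side converges absolutely.

\begin{thm}\label{length}
Every finite orthonormal system in $H^1_\A$ satisfies
\begin{equation*}
\|b\|^2\le\tfrac43\,T\qquad\mbox{and}\qquad\|b\|^2\le C_d\,Z\,.
\end{equation*}
\end{thm}

The first bound rests on the vector-valued inequality of Read and Schulz \cite[Section 2]{RS}. It states that if $\mathcal H$ is a separable Hilbert space, if $\psi_1,\dots,\psi_N\in H^1(\R,\mathcal H)$ are orthonormal in $L^2(\R,\mathcal H)$, and if $G(s)$ is the Gram matrix of the vectors $\psi_n(s)$, then
\begin{equation}\label{RS}
\frac{\pi^2}4\int_\R\Tr\big[G(s)^3\big]\,ds\le\sum_{n=1}^N\int_\R\|\psi_n'(s)\|^2_{\mathcal H}\,ds\,.
\end{equation}
We combine it with the method of rotations of Calder\'on and Zygmund and with Cotlar's identity for the Hilbert transform. The second bound uses symmetrisation over the vertices of a triangle. This idea goes back to Melnikov \cite{M} and was applied to many-particle Hardy inequalities in \cite{HHLT}.

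\begin{proof}
\emph{First inequality.} For $\omega\in\mathbb S^{d-1}$ let
\begin{equation*}
P_\omega(s)=\int_{\omega^\perp}P(s\,\omega+x')\,dx'\,,\qquad Q_\omega(s)={\rm p.v.}\!\int_\R\frac{P_\omega(t)}{s-t}\,dt\,.
\end{equation*}
The matrix $Q_\omega-i\pi P_\omega$ is the boundary value of $\int P_\omega(t)\,(\zeta-t)^{-1}dt$, which is analytic in the upper half-plane and decays like $1/|\zeta|$. So the trace of its cube has integral zero. The imaginary part of this identity reads
\begin{equation*}
\int_\R\Tr\big[Q_\omega^2\,P_\omega\big]\,ds=\frac{\pi^2}3\int_\R\Tr\big[P_\omega^3\big]\,ds\,.
\end{equation*}
Apply \eqref{RS} with $\mathcal H=L^2(\omega^\perp)$ to the functions
\begin{equation*}
\psi_n(s,x')=\exp\Big(-i\int_0^s\omega\cdot\A(t\,\omega+x')\,dt\Big)\,\phi_n(s\,\omega+x')\,,
\end{equation*}
whose Gram matrix is $P_\omega(s)$ up to transposition. We get
\begin{equation}\label{oneD}
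\int_{\R^d}|Q_\omega(\omega\cdot x)\,\phi(x)|^2\,dx=\int_\R\Tr\big[Q_\omega^2\,P_\omega\big]\,ds\le\frac43\,\|\omega\cdot D\phi\|^2\,.
\end{equation}

Let $d\omega$ be the normalised measure on the sphere. By symmetry,
\begin{equation*}
\int\frac{\omega_k\,(\omega\cdot r)}{(\omega\cdot r)^2+\varepsilon^2}\,d\omega=\frac{r_k}{|r|^2}\int\frac{(\omega\cdot r)^2}{(\omega\cdot r)^2+\varepsilon^2}\,d\omega\,.
\end{equation*}
Multiplying by $P(x-r)$, integrating in $r$ and letting $\varepsilon\to0$, we find $B_k(x)=\int\omega_k\,Q_\omega(\omega\cdot x)\,d\omega$. The functions $\sqrt d\,\omega_k$ are orthonormal, so Bessel's inequality gives
\begin{equation*}
\sum_k|b_k(x)|^2\le d\int|Q_\omega(\omega\cdot x)\,\phi(x)|^2\,d\omega\,.
\end{equation*}
Since $\int\|\omega\cdot D\phi\|^2\,d\omega=T/d$, the first inequality follows from \eqref{oneD}.

\medskip
\emph{Second inequality.} For a real function $f$ of three points $x,y,z\in\R^d$ put
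\begin{equation*}
[\,f\,]=\iiint f(x,y,z)\;\re\Tr\big[P(x)\,P(y)\,P(z)\big]\,dx\,dy\,dz\,.
\end{equation*}
This number does not change when the arguments of $f$ are permuted. Let $\alpha_1,\alpha_2,\alpha_3$ be the angles of the triangle at $x,y,z$, let $r_1,r_2,r_3$ be the opposite sides, and let $t=\cos\alpha_1$. All the integrals below converge absolutely. By the definition of $b$ and by \eqref{norm},
\begin{equation}\label{XY}
Y:=\Big[\frac t{r_2r_3}\Big]=\frac{\|b\|^2}{d^2}\,,\qquad\Big[\frac1{r_1^2}\Big]=\frac{2\,Z}{d\,(d-2)}\,.
\end{equation}

Let $\delta$ be the diameter of the circumscribed circle, so that $r_j=\delta\sin\alpha_j$. With $S=\prod\sin\alpha_j$ and $\Pi=\prod\cos\alpha_j$, the angles of a triangle satisfy
\begin{equation*}
\sum\sin2\alpha_j=4\,S\,,\qquad\sum\sin4\alpha_j=-32\,S\,\Pi\,,\qquad\sum\cos^2\alpha_j=1-2\,\Pi\,.
\end{equation*}
Moreover $1/(r_2r_3)=\sin\alpha_1/(\delta^2S)$ and $\sin\alpha\,\cos^3\alpha=\frac14\sin2\alpha+\frac18\sin4\alpha$. Therefore the sums over the three cyclic permutations of
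\begin{equation*}
\frac t{r_2r_3}\,,\qquad\frac{t^3}{r_2r_3}\,,\qquad\frac{1-t^2}{r_1^2}\,,\qquad\frac{1-t^4}{r_1^2}
\end{equation*}
are, in this order,
\begin{equation*}
\frac2{\delta^2}\,,\qquad\frac{1-4\,\Pi}{\delta^2}\,,\qquad\frac3{\delta^2}\,,\qquad\frac{4-2\,\Pi}{\delta^2}\,.
\end{equation*}
It follows that
\begin{equation}\label{ident}
\Big[\frac{1-t^2}{r_1^2}\Big]=\frac32\,Y\,,\qquad\Big[\frac{1-t^4}{r_1^2}\Big]=\frac74\,Y+\frac12\,\Big[\frac{t^3}{r_2r_3}\Big]\,.
\end{equation}

Next, consider
\begin{equation*}
g_3(t)=t^3-\frac{3\,t}{d+2}\,,\qquad g_4(t)=t^4-\frac{6\,t^2}{d+3}+\frac3{(d+1)(d+3)}\,.
\end{equation*}
These are monic Gegenbauer polynomials for the unit spheres of $\R^d$ and of $\R^{d-1}$, respectively. By the addition theorem (see \cite{Sch}), on the corresponding sphere $g_j(\xi\cdot\eta)$ is a finite sum of products $h(\xi)\,h(\eta)$ with real spherical harmonics $h$. We claim that
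\begin{equation}\label{pos}
\Big[\frac{g_3(t)}{r_2r_3}\Big]\ge0\,,\qquad\Big[\frac{g_4(t)}{r_1^2}\Big]\ge0\,.
\end{equation}
Fix $x$ and note that $\Tr[P(x)P(y)P(z)]=(P(y)\phi(x))^*\,P(z)\phi(x)$. In the first expression the integral over $y$ and $z$ is thus a sum of the squares
\begin{equation*}
\Big|\int h\Big(\frac{y-x}{|y-x|}\Big)\,\frac{P(y)\,\phi(x)}{|y-x|}\,dy\,\Big|^2\,.
\end{equation*}
In the second expression we use \eqref{planes} to replace the weight $r_1^{-2}$ by an integral over planes $\Sigma$ containing $y$ and $z$. For $x\notin\Sigma$ the vectors $y-x$, $y\in\Sigma$, span a space of dimension $d-1$. Taking the harmonics $h$ on the unit sphere of that space, we see that the integral over $\Sigma\times\Sigma$ is a sum of the squares
\begin{equation*}
\Big|\int_\Sigma h\Big(\frac{y-x}{|y-x|}\Big)\,P(y)\,\phi(x)\,dy\,\Big|^2\,.
\end{equation*}
This proves \eqref{pos}.

Finally, \eqref{pos} and \eqref{ident} give
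\begin{multline*}
g_4(1)\,\Big[\frac1{r_1^2}\Big]\ge\Big[\frac{1-t^4}{r_1^2}\Big]-\frac6{d+3}\,\Big[\frac{1-t^2}{r_1^2}\Big]\\
\ge\Big(\frac74+\frac3{2\,(d+2)}-\frac9{d+3}\Big)\,Y=\frac{(d-1)(7d+12)}{4\,(d+2)(d+3)}\,Y\,.
\end{multline*}
Since $g_4(1)=\frac{d\,(d-2)}{(d+1)(d+3)}$, this is $\|b\|^2\le C_d\,Z$ by \eqref{XY}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{A Hardy inequality for orthonormal systems}

\begin{thm}\label{Hardy}
Let $d\ge3$ and let $\phi_1,\dots,\phi_N\in H^1_\A$ be orthonormal in $L^2(\R^d)$. Then
\begin{equation*}
\frac{d\,(d-2)}2\iint\frac{|U(x,y)|^2}{|x-y|^2}\,dx\,dy\le R_d\sum_{n=1}^N\int_{\R^d}|(i\,\nabla+\A)\,\phi_n|^2\,dx\,.
\end{equation*}
\end{thm}

For $\A=0$ a single Gaussian gives $Z=T$, so $R_d$ cannot be replaced by a number smaller than $1$. The estimate \eqref{sumrule} below is a sum rule of the type introduced by Harrell and Stubbe \cite{HS} and applied to Lieb-Thirring inequalities in \cite{St}. Here we use it for a non-local operator.

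\begin{proof}
Fix $\A$ and let $\kappa$ be the supremum of $Z/T$ over all finite orthonormal systems in $H^1_\A$. By \eqref{pb} and Theorem \ref{length}, $\kappa\le\min\{2/\sqrt3,\,C_d\}$. We may assume that $\kappa>1$.

We first construct almost optimal systems which consist of eigenfunctions. Let $0<\varepsilon<1/2$. Choose an orthonormal system in $C_0^\infty(\R^d)$ whose data $U_0,T_0,Z_0$ satisfy $Z_0\ge(1-\varepsilon)\,\kappa\,T_0$, and an open ball $\Omega$ containing its support. Put $\mu=d\,(d-2)/\kappa$ and consider the form
\begin{equation*}
q[f]=\|Df\|^2-\mu\iint\frac{\overline{f(x)}\,U_0(x,y)\,f(y)}{|x-y|^2}\,dx\,dy
\end{equation*}
on the closure of $C_0^\infty(\Omega)$ in $H^1_\A$. The second term is bounded in $L^2(\Omega)$. Bounded subsets of the form domain are bounded in $W_0^{1,1}(\Omega)\cap L^{2d/(d-2)}(\Omega)$, hence precompact in $L^2(\Omega)$. So $q$ has discrete spectrum. Let $-\nu_1,\dots,-\nu_N$ be all its negative eigenvalues, and let
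\begin{equation*}
\Lambda={\rm diag}\,(\nu_1,\dots,\nu_N)\,,\qquad E=\Tr\Lambda\,.
\end{equation*}
Using the chosen system as trial functions we get
\begin{equation*}
E\ge\frac{2Z_0}\kappa-T_0\ge\frac{Z_0}\kappa-\varepsilon\,T_0>0\,.
\end{equation*}
From now on $\phi_1,\dots,\phi_N$ are the corresponding orthonormal eigenfunctions, extended by zero, and $U,P,T,Z,p,b$ refer to them. Completing the square in the identity $-E=\sum q[\phi_n]$, we obtain
\begin{equation*}
\Big(T-\frac Z\kappa\Big)+\frac1\kappa\,\|U-U_0\|_*^2=\frac{Z_0}\kappa-E\le\varepsilon\,T_0\,.
\end{equation*}
Both terms on the left are non-negative. Since $Z_0/T_0\to\kappa$, we conclude that
\begin{equation}\label{limits}
\frac E{T_0}\to1\,,\qquad\frac Z{T_0}\to\kappa\,,\qquad\frac T{T_0}\to1\qquad\mbox{as }\varepsilon\to0\,.
\end{equation}

We now introduce a third vector $w$, which has the same scalar product with $p$ and with $b$. Set
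\begin{equation*}
M_k=\int x_k\,P(x)\,dx\,,\qquad K_k=\frac{\Lambda M_k+M_k\Lambda}2\,,\qquad w_k=\frac2d\,(K_k-x_k\Lambda)\,\phi\,.
\end{equation*}
The matrix $P$ belongs to $W^{1,1}$ and has compact support. By \eqref{dP} and \eqref{norm},
\begin{equation}\label{wp}
\langle w,p\rangle=\frac1d\sum_k\int\Tr\big[(K_k-x_k\Lambda)\,\partial_kP\big]\,dx=E\,.
\end{equation}
Write $J(x,y)=\frac12\,(P(x)P(y)+P(y)P(x))$. Symmetrising in $x$ and $y$, and then using \eqref{norm}, we find
\begin{multline}\label{wb}
\langle w,b\rangle=2\sum_k\iint\frac{x_k-y_k}{|x-y|^2}\;\Tr\big[(x_k\Lambda-K_k)\,J(x,y)\big]\,dx\,dy\\
=\iint\Tr\big[\Lambda\,J(x,y)\big]\,dx\,dy=E\,.
\end{multline}

To estimate $\|w\|$, test the eigenvalue equation for $\phi_n$ with $x_k^2\,\phi_n$ and take the real part. This gives
\begin{equation*}
q[x_k\phi_n]+\nu_n\,\|x_k\phi_n\|^2=1+\frac\mu2\iint\frac{(x_k-y_k)^2}{|x-y|^2}\;\overline{\phi_n(x)}\,U_0(x,y)\,\phi_n(y)\,dx\,dy\,.
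\end{equation*}
As $U_0$ is the kernel of a projection, the sum of the right hand sides over $k$ is at most $d+\mu/2$. On the other hand, the $\phi_m$ span the whole negative spectral subspace of $q$, so that $q[x_k\phi_n]\ge-\sum_m\nu_m\,|(M_k)_{mn}|^2$. Multiplying by $\nu_n$ and summing, we arrive at
\begin{equation}\label{sumrule}
\sum_k\Big(\sum_n\nu_n^2\,\|x_k\phi_n\|^2-\sum_{m,n}\nu_m\nu_n\,|(M_k)_{mn}|^2\Big)\le\Big(d+\frac\mu2\Big)E\,.
\end{equation}
By orthonormality,
\begin{equation*}
\|(K_k-x_k\Lambda)\,\phi\|^2=\sum_n\nu_n^2\,\|x_k\phi_n\|^2-\sum_{m,n}\Big(\frac{\nu_m+\nu_n}2\Big)^2\,|(M_k)_{mn}|^2\,.
\end{equation*}
Since $(\nu_m+\nu_n)^2\ge4\,\nu_m\nu_n$, the estimate \eqref{sumrule} implies
\begin{equation}\label{ww}
\|w\|^2\le\Big(\frac4d+\frac{2\,(d-2)}{d\,\kappa}\Big)E\,.
\end{equation}

It remains to apply the Cauchy-Schwarz inequality to $w-p$ and $b-\kappa\,p$. By \eqref{pb}, \eqref{wp} and \eqref{wb} it reads
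\begin{equation*}
\big((1-\kappa)\,E-Z+\kappa\,T\big)^2\le\big(\|w\|^2-2E+T\big)\big(\|b\|^2-2\kappa\,Z+\kappa^2\,T\big)\,.
\end{equation*}
Insert \eqref{ww} and Theorem \ref{length}, divide by $T_0^2$ and let $\varepsilon\to0$. In view of \eqref{limits},
\begin{equation*}
(\kappa-1)^2\le\Big(\frac4d+\frac{2\,(d-2)}{d\,\kappa}-1\Big)\Big(\min\Big\{\frac43\,,\,C_d\,\kappa\Big\}-\kappa^2\Big)\,.
\end{equation*}
The first factor on the right equals $\kappa^{-1}\big(2-\kappa+\frac4d\,(\kappa-1)\big)>0$. Hence $F_d(\kappa)\le\min\{4/(3\kappa),\,C_d\}$. The left hand side is increasing in $\kappa$ and the right hand side is non-increasing, so $\kappa\le R_d$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Lieb-Thirring inequalities for magnetic Schr\"odinger operators}

We now prove Theorem \ref{main} by a version of the lifting of \cite{LW}, averaged over rotations. Let first $\gamma=1$. By the variational principle it is enough to show that
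\begin{equation}\label{goal}
\int V(x)\,U(x,x)\,dx-T\le R_d\,L^{cl}_{d,1}\int V^{1+d/2}\,dx
\end{equation}
for every finite orthonormal system in $C_0^\infty(\R^d)$.

For almost every plane $\Sigma$ of dimension $d-2$, the restrictions of $\A$ and $V$ belong to $L^2_{\rm loc}(\Sigma)$ and $L^{1+d/2}(\Sigma)$. Let $D_\Sigma$ be the part of $D$ tangent to $\Sigma$, and let $W_\Sigma\ge0$ be the negative part of $D_\Sigma^*D_\Sigma-V$ in $L^2(\Sigma)$. The theorem of Laptev and Weidl quoted in the introduction, with exponent $2$ and dimension $d-2$, gives
\begin{equation*}
\Tr\big[W_\Sigma^2\big]\le L^{cl}_{d-2,2}\int_\Sigma V^{1+d/2}=8\pi\,L^{cl}_{d,1}\int_\Sigma V^{1+d/2}\,.
\end{equation*}
Let $U_\Sigma\ge0$ be the finite rank operator in $L^2(\Sigma)$ with kernel $U|_{\Sigma\times\Sigma}$. Then
\begin{equation*}
\sum_n\int_\Sigma\big(V\,|\phi_n|^2-|D_\Sigma\phi_n|^2\big)\le\Tr\big[U_\Sigma W_\Sigma\big]\le\frac{2\pi}{R_d}\,\Tr\big[U_\Sigma^2\big]+\frac{R_d}{8\pi}\,\Tr\big[W_\Sigma^2\big]\,.
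\end{equation*}
Integrate this with respect to $d\Sigma$. The tangential kinetic energy gives $\frac{d-2}d\,T$, and $\int\Tr[U_\Sigma^2]\,d\Sigma=Z/(\pi d)$ by \eqref{planes}. Thus
\begin{equation*}
\int V(x)\,U(x,x)\,dx-\frac{d-2}d\,T\le\frac2d\,\frac Z{R_d}+R_d\,L^{cl}_{d,1}\int V^{1+d/2}\,dx\,.
\end{equation*}
Theorem \ref{Hardy} says that $Z/R_d\le T$, and \eqref{goal} follows.

For $\gamma>1$ we argue as Aizenman and Lieb \cite{AL}. Write
\begin{equation*}
|\lambda|^\gamma=\gamma\,(\gamma-1)\int_0^\infty(|\lambda|-s)_+\,s^{\gamma-2}\,ds
\end{equation*}
and apply the case $\gamma=1$ to the potentials $(V-s)_+$. Since
\begin{equation*}
\gamma\,(\gamma-1)\,L^{cl}_{d,1}\int_0^\infty(V-s)_+^{1+d/2}\,s^{\gamma-2}\,ds=L^{cl}_{d,\gamma}\,V^{\gamma+d/2}\,,
\end{equation*}
this proves Theorem \ref{main}. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\begin{thebibliography}{99}\small

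\bibitem{AL} M. Aizenman and E. H. Lieb, On semi-classical bounds for eigenvalues of Schr\"odinger operators, Phys. Lett. A 66 (1978), 427--429.

\bibitem{CR} T. Carvalho Corso and T. Ried, On a variational problem related to the Cwikel-Lieb-Rozenblum and Lieb-Thirring inequalities, Comm. Math. Phys. 406 (2025).

\bibitem{DLL} J. Dolbeault, A. Laptev and M. Loss, Lieb-Thirring inequalities with improved constants, J. Eur. Math. Soc. 10 (2008), 1121--1126.

\bibitem{EF} A. Eden and C. Foias, A simple proof of the generalized Lieb-Thirring inequalities in one-space dimension, J. Math. Anal. Appl. 162 (1991), 250--254.

\bibitem{FHJN} R. L. Frank, D. Hundertmark, M. Jex and P. T. Nam, The Lieb-Thirring inequality revisited, J. Eur. Math. Soc. 23 (2021), 2583--2600.

\bibitem{FI} R. L. Frank and P. Ivanisvili, The sharp Lieb-Thirring inequality in two dimensions at small exponents, arXiv:2612.36743.

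\bibitem{HS} E. M. Harrell II and J. Stubbe, On trace identities and universal eigenvalue estimates for some partial differential operators, Trans. Amer. Math. Soc. 349 (1997), 1797--1809.

\bibitem{HHLT} M. Hoffmann-Ostenhof, T. Hoffmann-Ostenhof, A. Laptev and J. Tidblom, Many-particle Hardy inequalities, J. London Math. Soc. 77 (2008), 99--114.

\bibitem{LW} A. Laptev and T. Weidl, Sharp Lieb-Thirring inequalities in high dimensions, Acta Math. 184 (2000), 87--111.

\bibitem{LT} E. H. Lieb and W. Thirring, Inequalities for the moments of the eigenvalues of the Schr\"odinger Hamiltonian and their relation to Sobolev inequalities, Studies in Mathematical Physics, Princeton University Press, 1976, 269--303.

\bibitem{M} M. S. Melnikov, Analytic capacity: discrete approach and curvature of measure, Sb. Math. 186 (1995), 827--846.

\bibitem{O} OpenAI, Sharp one-dimensional Lieb-Thirring inequalities for matrix potentials, preprint (2026), github.com/openai/math.

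\bibitem{RS} L. Read and M. R. Schulz, The sharp one-dimensional Lieb-Thirring inequality for the sum of eigenvalues, arXiv:2609.10478.

\bibitem{Sch} I. J. Schoenberg, Positive definite functions on spheres, Duke Math. J. 9 (1942), 96--108.

\bibitem{St} J. Stubbe, Universal monotonicity of eigenvalue moments and sharp Lieb-Thirring inequalities, J. Eur. Math. Soc. 12 (2010), 1347--1353.

\bibitem{CDL} Sharp Lieb-Thirring inequalities via compensated dimensional lifting, preprint, arXiv:2612.37724.

\end{thebibliography}
\end{document}
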